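\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\TRO}{\mathrm{TRO}}
\newcommand{\TRT}{\mathrm{TRT}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
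\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A twisted relative trace formula with explicit singular terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the local hypotheses from Hahn's simple twisted relative trace formula, and we express the whole geometric side through zeta integrals of prehomogeneous vector spaces.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we extend the simple twisted relative trace formula of Hahn \cite{H} to arbitrary test functions and give a closed formula for its geometric side. In \cite{H} the test function has elliptic support at one place, has strongly regular support at a second, and is supercuspidal at a third. Getz and Hahn \cite{GH} treat more general subgroups, but they still require cuspidal image and allow only closed elliptic orbits to meet the support. Without the support conditions, orbits that are not closed contribute, and their orbital integrals diverge in general.

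For the Guo--Jacquet symmetric spaces, Chaudouard and Li \cite{CL} prove a coarse formula for all test functions, compute the regular semisimple terms, and reduce the other terms to nilpotent contributions. Chaudouard \cite{C} expresses the unipotent contribution for the pair $(\mathrm{GL}_n(D),\mathrm{GL}_n(E))$ by zeta integrals, for a restricted class of test functions. General regularization procedures are due to Sakellaridis \cite{Sa} and Zydor \cite{Z}. For Arthur's trace formula, the use of prehomogeneous zeta integrals is a program of Hoffmann \cite{Ho}; see also \cite{HW,FL}. We know of no earlier computation of the singular terms for a general pair of involutions.

Let $G$ be a connected reductive group over a number field $F$ with ad\`ele ring $\A$, and let $\sigma,\theta$ be commuting involutions of $G$. In \cite{H} one has $G=\mathrm{Res}_{M/F}G_0$, and $\theta$ is the composite of $\sigma$ with the Galois automorphism. The group
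$$
H:=(G^\sigma\times G^\theta)^\circ
$$
acts on $G$ by $(h_1,h_2)g=h_1gh_2^{-1}$. Let $\mu$ be a unitary character of $H(\A)$ that is trivial on $H(F)$ and on $H(\A)\cap(A_G\times A_G)$, where $A_G$ is the usual central complement to the Harish-Chandra subgroup ${}^1G(\A)$.

In \S\ref{defs} we define a finite set $\mathcal F$ of convex polyhedra, and we attach to each $\ff\in\mathcal F$ a combinatorial constant $b(\ff)$, a Levi subgroup $L_\ff\leq H$ and a subset $G_\ff\subset G(F)$. Our main result is the following.

\begin{theorem}\label{main}
Let $f\in C_c^\infty(G(\A))$.
\begin{enumerate}
\item For each $\ff\in\mathcal F$ the sum of weighted orbital integrals
$$
Z_\ff(f,z):=\sum_{\{g\}}c_\ff(g)\,\TRO_{\ff,g}(f,z),
$$
taken over the relevant $L_\ff(F)$-classes in $G_\ff$, converges absolutely for $\mathrm{Re}\,z\gg0$ and continues meromorphically to $\CC$.
\item We have
\begin{equation}\label{main-eqn}
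\lim_{z\to0}\ \sum_{\ff\in\mathcal F}\frac{b(\ff)}{z^{\dim\ff}}\,Z_\ff(f,z)=\sum_\chi J_\chi(f).
\end{equation}
The limit exists, and the sum over the cuspidal data $\chi$ of $G$ converges absolutely.
\item If $\chi$ is given by a cuspidal representation $\pi$ of ${}^1G(\A)$, then $J_\chi(f)$ is the twisted relative trace $\TRT^\mu(\pi(f^1))$ of \cite{H}. If $f=\otimes_vf_v$ is $F$-supercuspidal at one place, then all other $J_\chi(f)$ vanish.
\end{enumerate}
\end{theorem}

\noindent{\it Remarks.}
(1) Here $c_\ff(g)$ is a volume, $\TRO_{\ff,g}$ is defined in \eqref{TRO}, and $J_\chi$ in \eqref{Jchi}. A local function is $F$-supercuspidal if all its translates have integral zero over the unipotent radical of each proper $F$-parabolic subgroup of $G$.

(2) The polyhedron $\ff=\{0\}$ has $b(\ff)=1$, and its term is the sum of the weighted orbital integrals of all relevant semisimple classes. Under the support hypotheses of \cite{H} the other terms vanish and the weights equal $1$. This recovers Hahn's theorem.

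(3) Each $Z_\ff$ is a finite sum of weighted zeta integrals of regular prehomogeneous vector spaces. For example, let $G=\mathrm{PGL}_2$, let $\sigma=\theta$ fix the diagonal torus, and let $\mu=1$. Then the elements with semisimple part $1$ contribute the constant term at $z=0$ of a sum of two Tate integrals.

(4) For non-cuspidal $\chi$, the term $J_\chi$ is a regularized integral of the kernel $K_\chi$; we do not expand it in Eisenstein series. As in Arthur's formula, the individual terms depend on a maximal compact subgroup and on a point $T$.

\medskip
We restate and prove Theorem \ref{main} in \S\ref{spec}. For the geometric side we dilate the test function in the directions normal to a closed orbit. Local uniqueness shows that the regularized integral is an exponential polynomial in the dilation parameter, so it is determined by its asymptotic behavior. This behavior is governed by the vertices of $\mathcal F$, as in Brion's formula \cite{Br}. Homogeneity of nilpotent terms also appears in \cite{C}. The description of theta series at infinity by a fan follows the ideas of \cite{Sa,Z}, and the treatment of poles follows those of Berline and Vergne \cite{BV}.

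\section{Preliminaries}

\subsection{Groups and measures}
By restriction of scalars we assume $F=\QQ$. Stabilizers are denoted by subscripts, and $[L]:=L(F)\bs L(\A)$. Embed $G\rtimes(\ZZ/2)^2$ in some $\mathrm{SL}(U_1)$, where the two generators act on $G$ by $\sigma$ and $\theta$, and put $U=U_1\oplus U_1$. Then $\End(U)$ contains $\fg\times\fg$. As an off-diagonal block it also contains $G$, compatibly with the action of $H$. Let $\la\,,\ra$ be the trace form on $\End(U)$. It is positive definite on the real cocharacter space of any torus.

Fix a minimal parabolic subgroup $P_0\leq H$, a maximal split torus $A_0\leq P_0$, and a maximal compact subgroup $\KK\leq H(\A)$ in good position. Let $\fa=X_*(A_0)\otimes\RR=\Lie A_0(\RR)$, and let $\Psi$ be the set of nonzero weights of $A_0$ on $\End(U)$. It spans $\fa^*$ and contains the roots of $H$. Let $\fb_0\subset\fa$ be the Lie algebra of the intersection of $H(\RR)$ with the diagonal of $A_G$.

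Real cocharacter spaces carry Euclidean measure. The groups $\KK\cap L(\A)$, for $L$ a standard Levi subgroup, and the quotients $[N]$, for $N$ unipotent, have volume $1$. Measures on standard Levi subgroups are chosen so that $dl=\delta_P(m)^{-1}dn\,dm\,dk$ for each standard parabolic $P=MN\leq L$. The letter $\Omega$ denotes a suitable compact set, and $\|\cdot\|$ is a height.

\subsection{Reduction theory}
Let $HC:H(\A)\to\fa$ be the Iwasawa projection. Fix a sufficiently regular $T\in\fa$ and put $Y(h)=HC(h)-T$. We use the following standard estimate, valid in any reductive group. If $u$ is dominant and $\delta$ is a rational point of $P_0wP_0$, then
\begin{equation}\label{bruhat}
\la u,HC(\delta e^Xy)\ra\leq\la u,wX\ra+O(1+\log\|y\|).
\end{equation}

Let $L$ be a standard Levi subgroup and $l\in L(\A)$. By \cite[Lemma 6.4]{A1} there is a unique pair of a standard parabolic $Q\leq L$ and $\delta\in Q(F)\bs L(F)$ such that, in Arthur's notation, $F^Q(\delta l,T)\tau_Q^L(Y(\delta l))=1$. Let $\kappa_L(l)$ be the projection of $Y(\delta l)$ to $\fa_Q$. It is $L$-dominant and right invariant under $\KK\cap L(\A)$. It has the same projection to $\fa_L$ as $Y(l)$, and it commutes with translation by $\fa_L$. We use three facts.
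\begin{itemize}
\item[(R1)] One has $l\in L(F)e^{\kappa_L(l)}\Omega$. If $X^+$ is the $L$-dominant conjugate of $X\in\fa$, then $\kappa_L(e^Xy)-X^+$ and $\kappa_L(ly)-\kappa_L(l)$ are $O(1+\log\|y\|)$.
\item[(R2)] Let $P=MN\leq L$ be standard. The set of $nmk\in P(F)\bs L(\A)$ with $\kappa_M(m)$ positive on the roots in $N$ maps bijectively to the set of $l\in[L]$ with $\kappa_L(l)$ positive on these roots. On it, $\kappa_L(nmk)=\kappa_M(m)$.
\item[(R3)] If $R\leq L$ is reductive, the height on $[R]$ is bounded by a power of the height on $[L]$.
\end{itemize}
Fact (R1) follows from the definition of $F^Q$ and \eqref{bruhat}. Fact (R2) follows from the uniqueness of $(Q,\delta)$. Fact (R3) is in \cite[Proposition A.1.1]{BP}.

Let $R\leq L$ be connected reductive. Let $\fs$ be the real cocharacter space of its maximal split central torus, and let $\fb\subset\fs\cap\fa_L$ be a subspace. For $u\in\fs$ put
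$$
d(u,l)=\la\delta u\delta^{-1},Y(\delta l)\ra,
$$
where $\delta\in L(F)$ makes $\delta u\delta^{-1}$ an $L$-dominant element of $\fa$. On $\fs'=\fs\cap\fb^\perp$, the function $u\mapsto-d(u,l)$ is the support function of a polytope $\Pi(l)\subset\fs'$. Indeed, when $\fs\subset\fa$, this polytope is the projection of the convex hull of Arthur's positive orthogonal set $\{w^{-1}(T-HC(wl))\}_w$; see \cite[\S\S11, 17]{A3}. We define the weight
\begin{equation}\label{weight}
v_{R,\fb}(l):=\vol_{\fs'}\Pi(l)\geq0.
\end{equation}
It is left $R(\A)$-invariant, since $\Pi(rl)$ is a translate of $\Pi(l)$.

\subsection{Jordan decomposition}
Put $\theta_g=g\theta g^{-1}$ and $a_g=\sigma\theta_g$. We call $g\in G$ \emph{semisimple} if $a_g$ is semisimple. This agrees with the notion used in \cite{H}. For semisimple $\gamma$ let
$$
V_\gamma=\{(v_1,v_2)\in\fg^{-\sigma}\times\fg^{-\theta}:v_1\gamma=\gamma v_2\},
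$$
and write $\exp(v)\gamma:=\exp(v_1)\gamma$. Then $\Lie H_\gamma\oplus V_\gamma$ is a $\ZZ/2$-graded Lie algebra, isomorphic under the first projection to the reductive Lie algebra $\fg^{a_\gamma}$.

\begin{lemma}\label{jordan}
Each $g\in G(F)$ is uniquely of the form $\exp(v)\gamma$ with $\gamma\in G(F)$ semisimple and $v\in V_\gamma(F)$ nilpotent. Semisimple elements have closed $H$-orbits.
\end{lemma}

\begin{proof}
Write the unipotent part of $a_g$ as $\exp(-2v_1)$. Both $\sigma$ and $\theta_g$ invert $a_g$, so both send $v_1$ to $-v_1$. Hence $\gamma=\exp(-v_1)g$ satisfies $a_\gamma=a_g\exp(2v_1)$, which is the semisimple part of $a_g$. Conversely, if $g=\exp(v)\gamma$ as in the statement, then $a_g=a_\gamma\exp(-2v_1)$ is the Jordan decomposition of $a_g$.

For the last assertion we use Richardson's argument \cite{R}. The set $Z$ of $g$ with $a_g$ conjugate to $a_\gamma$ is closed. If $Xg$ is tangent to $Z$ at $g$, then $(1-\theta_g)X\in(1-a_g)\fg$. As $a_g$ is semisimple, this gives $X\in\fg^{\theta_g}+(1-a_g)\fg\subset\fg^{\theta_g}+\fg^\sigma$. So every $H$-orbit in $Z$ is open in $Z$, and therefore closed.
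\end{proof}

\begin{lemma}\label{finite}
Let a connected reductive group $R$ act on an affine variety $Z$, and let $\Omega\subset Z(\A)$ be compact. Only finitely many $R(F)$-classes of points $x\in Z(F)$ with closed orbit satisfy $R(\A)x\cap\Omega\neq\emptyset$. For such $x$ the group $R_x$ is reductive, and $R_x^\circ(\A)\bs R(\A)\to Z(\A)$ is proper.
\end{lemma}

\begin{proof}
Compare \cite[\S4]{GH}. The invariants of $x$ lie in a set that is discrete and compact, so finitely many geometric orbits occur. Embed $Z$ in a representation. By finiteness of the class number, each class in question meets one fixed lattice, and \cite[Theorem 6.9]{BHC} gives finiteness. Reductivity is Matsushima's theorem. The morphism $R_x^\circ\bs R\to Z$ is finite. By Lang's theorem and Hensel's lemma, $R_x^\circ(\A)\bs R(\A)$ is open and closed in $(R_x^\circ\bs R)(\A)$.
\end{proof}

\subsection{Germs with linear poles}
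Let $E$ be a Euclidean space. Consider meromorphic germs at $0\in E_\CC$ whose poles lie on finitely many real hyperplanes. A \emph{polar germ} has the form $\phi/\prod_{i=1}^k\la s,u_i\ra^{n_i}$, where $k,n_i\geq1$, the $u_i$ are independent, and $\phi$ is a holomorphic function of the projection of $s$ orthogonal to all $u_i$. By \cite{GPZ}, every germ is uniquely the sum of a holomorphic germ and a linear combination of polar germs. Let $\ev$ be the value at $0$ of the holomorphic part. The construction in \cite{GPZ} gives the following properties.
\begin{itemize}
\item[(E1)] $\ev(\phi_1\phi_2)=\ev(\phi_1)\ev(\phi_2)$ if $\phi_1,\phi_2$ depend on the projections of $s$ to two orthogonal subspaces.
\item[(E2)] $\ev$ is invariant under $s\mapsto zs$ for $z\in\CC^\times$. So it kills homogeneous germs of nonzero degree.
\item[(E3)] For a fixed denominator $q$, the number $\ev(\phi/q)$ is a fixed linear combination of finitely many Taylor coefficients of the holomorphic germ $\phi$.
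\end{itemize}
We write $\ev_{s_0}\phi=\ev\,\phi(s_0+\cdot)$. For a pointed polyhedral cone $C$, let $C^\vee$ be its dual cone inside its span. Let $I(C)$ be the rational function $\int_Ce^{-\la s,X\ra}dX$, which is homogeneous of degree $-\dim C$.

\subsection{Definitions and notations}\label{defs}
The hyperplanes $\alpha=0$ and $\alpha=1$, for $\alpha\in\Psi$, cut $\fb_0^\perp\subset\fa$ into relatively open polyhedra, which we call \emph{faces}. Let $\mathcal F$ be the set of dominant faces. The points of a face $\ff\in\mathcal F$ all define the same standard parabolic subgroup $P_\ff=L_\ff N_\ff$ of $H$. Let $\fb_\ff$ be the sum of $\fb_0$ and the direction space of $\ff$, and let $\nu_\ff$ be the point of the affine span of $\ff$ nearest to $0$. For a vertex $\nu$ of $\ff$ let $C_{\nu,\ff}=\RR_{>0}(\ff-\nu)$. Put
\begin{equation}\label{b}
b(\ff):=(-1)^{\dim\ff}\sum_{\nu\text{ vertex of }\ff}\ev_\nu I(C_{\nu,\ff}^\vee).
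\end{equation}
Thus $b=1$ for a vertex. For a segment from $\nu_1$ to $\nu_2$ with unit direction $e$, we have $b=\la\nu_2,e\ra^{-1}-\la\nu_1,e\ra^{-1}$, where $0^{-1}$ is read as $0$.

\begin{definition}
Let $G_\ff$ be the set of $g\in G(F)$ whose Jordan decomposition $g=\exp(x)\gamma$ satisfies
$$
e^\nu\gamma=\gamma\ \text{ and }\ [\nu,x]=x\ \text{ for all }\nu\in\ff,\qquad 2\nu_\ff\in[x,\fg\times\fg].
$$
\end{definition}
The last condition says that $2\nu_\ff$ is the neutral element of an $\mathfrak{sl}_2$-triple through $x$.

Fix $g\in G_\ff$ and drop the index $\ff$ from $P,L,N$. Let $V_\gamma^+\subset V_\gamma$ be the sum of the eigenspaces on which the points of $\ff$ have eigenvalue greater than $1$. For $l\in L(\A)$ put
$$
f_\ff(l,g)=\delta_P(l)^{-1}\int_\KK\int_{N_\gamma(\A)\bs N(\A)}\int_{V_\gamma^+(\A)}\mu(nlk)\,f\big((nlk)^{-1}(\exp(x+v)\gamma)\big)\,dv\,dn\,dk.
$$
The group $L_g^\circ$ is reductive (see \S\ref{orb}). On the left, $f_\ff(\cdot,g)$ transforms under $r\in L_g^\circ(\A)$ by the character
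$$
\mu(r)\,|\det(r|V_\gamma^+)|\,|\det(r|\Lie N_\gamma)|^{-1}.
$$
We call $g$ \emph{relevant} if this character is trivial. In that case, with $\fs$ attached to $L_g^\circ$ as above, we set
\begin{align}
c_\ff(g)&:=[L_g(F):L_g^\circ(F)]^{-1}\vol(e^\fs\bs[L_g^\circ]),\nonumber\\
\TRO_{\ff,g}(f,z)&:=\int_{L_g^\circ(\A)\bs L(\A)}f_\ff(l,g)\,v_{L_g^\circ,\fb_\ff}(l)\,e^{-z\la\nu_\ff,Y(l)\ra}\,dl.\label{TRO}
\end{align}

\section{Regularized integrals}\label{regint}

Let $B(X)$ be the unit ball about $X\in E$. All measures $\omega$ on $E$ are assumed to satisfy $|\omega|(B(X))\ll e^{c|X|}$ for some $c$. We call $\omega$ \emph{negligible at} $u\neq0$ if, on some open cone containing $u$, this bound holds for every $c<0$. We call it \emph{rapidly decreasing} if it is negligible at every $u$. Then $\hat\omega(s)=\int e^{-\la s,X\ra}d\omega$ is entire.

A \emph{difference operator} $D$ is a finite product of operators $\omega\mapsto\omega(\cdot+v)-c\,\omega$ with $v\neq0$. Its symbol $\hat D$ is the product of the functions $e^{\la s,v\ra}-c$. If $D\omega$ is rapidly decreasing for some $D$, we put
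$$
\hat\omega:=\widehat{D\omega}/\hat D,\qquad \int^*\omega:=\ev\hat\omega.
$$
These are independent of $D$ and linear in $\omega$.

Let $\Sigma$ be the fan of relatively open cones cut out by finitely many linear hyperplanes with zero intersection. A unit vector $u$ with $\RR_{>0}u\in\Sigma$ is a \emph{ray}. If $C$ lies in the closure of $C'$, we write $C\leq C'$ and let $C'/C$ be the projection of $C'$ to $C^\perp$. An \emph{eigenmeasure} for a subspace $W$ is a measure $e^{\lambda(X)}dX\otimes\omega'$ on $W\times W^\perp$, with $\lambda\in W_\CC^*$.

\begin{definition}
A measure $\omega$ is \emph{polyhedral} if for each nonzero $C\in\Sigma$ there is a finite sum $\omega_C$ of eigenmeasures for the span of $C$ such that $\omega-\omega_C$ is negligible at every point of $C$. We write $dX\otimes\omega^C$ for the summand with $\lambda=0$, and we put $\omega^{\{0\}}=\omega$.
\end{definition}

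The summands of $\omega_C$ with distinct $\lambda$ are linear combinations of translates of $\omega_C$. If $e^\lambda dX\otimes\omega'$ is negligible at $u$, then $\omega'$ is negligible at the projection of $u$, and it is zero if this projection is $0$. It follows that $\omega_C$ is unique. Now let $C\leq C'$. Then $\omega_C-\omega_{C'}$ is negligible at the points of $C'$ near a given point of $C$. Hence $\omega^C$ is polyhedral for the fan $\{C'/C\}$, and $(\omega^C)^{C'/C}=\omega^{C'}$.

\begin{lemma}\label{BVlemma}
Let $\omega$ be polyhedral. Then $\hat\omega$ is defined, and the function
$$
\sum_{C\in\Sigma}(-1)^{\dim C}I(C^\vee)\,\widehat{\omega^C}
$$
is holomorphic at $0$, with value $\int^*\omega$. Moreover, for $e\in E$,
\begin{equation}\label{stokes}
\ev(\la s,e\ra\hat\omega)=\sum_{u\text{ ray}}\la u,e\ra\int^*\omega^u.
\end{equation}
\end{lemma}

\begin{proof}
Some product $D$ of operators along rays kills every $\omega_C$ with $C\neq\{0\}$. Then $D\omega$ is rapidly decreasing, so the poles of $\hat\omega$ near $0$ lie on the hyperplanes $u^\perp$ with $u$ a ray.

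Fix a ray $u$. Choose $D'$, along rays other than $\pm u$, killing all $\omega_C$ with $C\not\subset\RR u$. Then $D'\omega$ is negligible away from $\pm u$. By the remarks above, $D'\omega_{\pm u}$ is a sum of measures $e^{\lambda t}dt\otimes\omega'$ with $\omega'$ rapidly decreasing. Thus
$$
D'\omega-1_{\la u,X\ra>0}\,D'\omega_u-1_{\la u,X\ra<0}\,D'\omega_{-u}
$$
is rapidly decreasing. Since $\hat D'$ does not vanish identically on $u^\perp$, the pole of $\hat\omega$ along $u^\perp$ is at most simple, with residue $\widehat{\omega^u}-\widehat{\omega^{-u}}$.

We claim that there are holomorphic germs $\phi_C$ on $C^\perp$ such that
\begin{equation}\label{BVdec}
\widehat{\omega^C}=\sum_{C'\geq C}I(C'/C)\,\phi_{C'}\qquad(C\in\Sigma).
\end{equation}
By induction on $\dim E$, they exist for $C\neq\{0\}$. Define $\phi_{\{0\}}$ by \eqref{BVdec}. Apply the residue formula to $\omega$ and to Lebesgue measure on each $C'$. By \eqref{BVdec} for the rays $\pm u$, the residue of $\phi_{\{0\}}$ along $u^\perp$ vanishes. This proves the claim.

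By (E1) and (E2) we have $\phi_C(0)=\int^*\omega^C$. Write $e$ as the sum of its components in the span of $C$ and in $C^\perp$. The same two properties show that $\ev(\la s,e\ra I(C)\phi_C)$ is $\la u,e\ra\phi_C(0)$ if $C=\RR_{>0}u$, and is $0$ otherwise. This gives \eqref{stokes}.

Finally, the nearest point map onto $\overline{C'}$ partitions the span of $C'$ into the cones $C-(C'/C)^\vee$ with $C\leq C'$. Lebesgue measure on a nonzero subspace has transform $0$. So for $C'\neq\{0\}$,
$$
\sum_{C\leq C'}I(C)\,(-1)^{\dim C'/C}I((C'/C)^\vee)=0.
$$
The same holds in each quotient fan. These identities invert the triangular system \eqref{BVdec}, and they show that $\phi_{\{0\}}$ is the function in the statement.
\end{proof}

\begin{lemma}\label{homotopy}
Let $\Theta$ be a measure on some space. Let $\kappa_0,\kappa_1$ be maps from that space to $E$ whose difference takes values in a compact set $B$, and put $\kappa_a=(1-a)\kappa_0+a\kappa_1$. Suppose that the image of $\Theta$ under $(\kappa_0,\kappa_1-\kappa_0)$ is polyhedral on $E\times B$, with translations acting on the first factor. Then $\int^*\kappa_{a*}\Theta$ is a polynomial in $a$, and its derivative is
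$$
-\sum_{u\text{ ray}}\int^*\Big(\kappa_{a*}\big(\la u,\kappa_1-\kappa_0\ra\Theta\big)\Big)^u.
$$
The degree is bounded in terms of any $D$ that makes the joint image rapidly decreasing.
\end{lemma}

\begin{proof}
The transform of $\kappa_{a*}\Theta$ has the form $\Phi(s,as)/\hat D(s)$ with $\Phi$ entire, so (E3) gives the polynomial property. The derivative of the transform in $a$ is $-\sum_e\la s,e\ra\hat\omega_e$, where $e$ runs over an orthonormal basis and $\omega_e=\kappa_{a*}(\la e,\kappa_1-\kappa_0\ra\Theta)$. Now apply \eqref{stokes}.
\end{proof}

\section{Theta series}

\begin{definition}
A \emph{datum} is a tuple $(L,R,V,\xi,\fb)$ as follows.
\begin{itemize}
\item $L$ is a standard Levi subgroup of $H$. The group $R$ is reductive and is the identity component of the stabilizer in $L$ of finitely many rational vectors of $\End(U)$.
\item The Lie algebra of some reductive subgroup of $G\times G$ has a grading by an abelian group such that $\Lie R$ is the piece of degree $0$ and $V$ is a piece of nonzero degree. We allow $V=0$.
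\item $\xi$ is a quasi-character of $[R]$.
\item $\fb\subset\fa_L$ is a rational subspace such that $e^\fb$ lies in $R(\RR)$, acts trivially on $V$, and is killed by $\xi$.
\end{itemize}
\end{definition}

We use two facts about graded Lie algebras \cite{V}. First, $R$ has finitely many geometric nilpotent orbits in $V$, so $R(\QQ_p)$ has finitely many nilpotent orbits in $V(\QQ_p)$. Second, over any field of characteristic $0$, a nilpotent $x\in V$ lies in a homogeneous $\mathfrak{sl}_2$-triple. Its neutral element $h_x\in\Lie R$ comes from a cocharacter of $R$; we put $h_0=0$.

Let $E=\fb^\perp\subset\fa$, with the fan cut out by $\Psi$. A \emph{test function} is a smooth function $\varphi$ on $L(\A)\times V(\A)$, compactly supported modulo $R(\A)$, with $\varphi(rl,rv)=\xi(r)\varphi(l,v)$. Put
$$
(y\varphi)(l,v)=\varphi(ly,v),\qquad \varphi_\tau(l,v)=\varphi(l,e^\tau v)\quad(\tau\geq0),
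$$
where the scalar $e^\tau$ acts at the real place. Let $\cN\subset V(F)$ be the set of nilpotent elements. For an $R(F)$-stable set $\cX\subset V(F)$ put
$$
\Theta(\cX,\varphi)(l)=\sum_{\delta\in R(F)\bs L(F)}\ \sum_{v\in\cX}\varphi(\delta l,v).
$$
We regard this as a measure on $e^\fb\bs[L]$.

The affine variety $L/R$ is a closed orbit $Lw_0$ in some representation. The number of contributing $\delta$ is bounded by the number of rational points $\delta^{-1}w_0$ in $l\Omega$, and so by a power of $\|l\|$. Together with (R3), this shows that $\Theta(\cX,\varphi)$ has moderate growth, with an exponent depending only on the datum.

A map $\kappa:e^\fb\bs[L]\to E$ is \emph{admissible} if it is the projection to $E$ of a finite convex combination $\sum c_i\kappa_L(ly_i)$, where the $y_i$ are finite ad\`elic points of $L$. We write $\kappa_L$ also for its own projection to $E$. Given a standard $P=MN\leq L$ and $k\in\KK\cap L(\A)$, write $ky_i\in N(\A)m_i\KK$ and put $\kappa^k(m)=\sum c_i\kappa_M(mm_i)$. This is admissible for $M$ and locally constant in $k$.

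\subsection{Descent}
Let $u\in E$ be $L$-dominant, let $c\geq0$, and assume $(u,c)\neq0$. Let $P=MN\leq L$ be the parabolic subgroup defined by $u$. Let $\eta$ run over representatives of
$$
R(F)\bs\{\eta\in L(F):\eta e^{\RR u}\eta^{-1}\subset R(\RR)\}/M(F).
$$
This set is finite, because the maximal split tori of $R$ are conjugate under $R(F)$. For each $\eta$ we conjugate the datum and $\cX$ by $\eta^{-1}$, and we replace $\varphi$ by $\varphi(\eta\,\cdot,\eta\,\cdot)$. This operation is recorded by a superscript $\eta$, which we omit in the following formulas.

Let $V^{u=c}$, $V^{u>c}$, $V^{u\geq c}$ be the indicated sums of eigenspaces of $u$. Define
\begin{align*}
\varphi_{u,c}(m,v)&=\delta_P(m)^{-1}\int_{(N\cap R)(\A)\bs N(\A)}\int_{V^{u>c}(\A)}\varphi(nm,v+v')\,dv'\,dn,\\
\xi_{u,c}(r)&=\xi(r)\,|\det(r|V^{u>c})|\,\delta_{P\cap R}(r)^{-1}.
\end{align*}
Then $(M,R\cap M,V^{u=c},\xi_{u,c},\fb)$ is a datum. The Iwasawa decomposition of $R$ shows that $\varphi_{u,c}$ is a test function for it. We record three properties.
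\begin{itemize}
\item[(D1)] The construction depends only on the signs of $\alpha(u)$ and $\alpha(u)-c$ for $\alpha\in\Psi$. In particular $(u,c)$ may be taken rational.
\item[(D2)] Suppose $X\in E$ is killed by every $\alpha\in\Psi$ with $\alpha(u)\in\{0,c\}$. Then translation by $e^X$ multiplies the theta series of $\varphi_{u,c}$ by $\xi_{u,c}(e^X)$.
\item[(D3)] Descent at $(u,c)$ followed by descent at $(u',0)$ is descent at $(u+\epsilon u',c)$, for small $\epsilon>0$.
\end{itemize}
For (D3), note that the $\eta$ index the $M(F)$-orbits of points of $L(F)/R(F)$ fixed by $e^{\RR u}$, and use Fubini's theorem. We call $\eta$ \emph{critical} if the eigenvalues in (D2) all equal $1$. In that case these $X$ can be added to $\fb$ in the descended datum.

We call $\cX$ \emph{saturated} at $(u,c)$ if, for every $\eta$,
$$
\cX\cap V^{u\geq c}=\cX_{u,c}+V^{u>c}(F),\qquad\text{where }\cX_{u,c}=\cX\cap V^{u=c}.
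$$
The set $\cN$ is always saturated.

A family of measures $\omega_\tau$ is \emph{negligible at} $(u,c)$ if $|\omega_\tau|(B(X))\ll_je^{-j(|X|+\tau)}$ for all $j$, for $(X,\tau)$ in a conical neighborhood of $(u,c)$.

\begin{proposition}\label{asymp}
Let $\kappa$ be admissible and let $\cX$ be saturated at $(u,c)$. Then
$$
\kappa_*\Theta(\cX,\varphi_\tau)-\sum_\eta\int_{\KK\cap L(\A)}\kappa^k_*\,\Theta\big(\cX^\eta_{u,c},(k\varphi_\tau)^\eta_{u,c}\big)\,dk
$$
is negligible at $(u,c)$, on a neighborhood depending only on the datum and $(u,c)$. The same holds for the joint image under $(\kappa_0,\kappa_1-\kappa_0)$, for any two admissible maps.
\end{proposition}

\begin{proof}
Suppose $|X-tu|+|\tau-tc|\leq\epsilon t$, with $t$ large and $\epsilon$ small. The constants $C$ below do not depend on $\varphi$, $\kappa$ or $\epsilon$.

By (R1) and (R2), the set $\kappa^{-1}(B(X))$ is identified with the set of $l=nmk$, modulo $e^\fb P(F)$, such that $\kappa^k(m)\in B(X)$. On this set each admissible map agrees with its Levi version. The set has volume $O(e^{Ct})$, and each of its points has a representative with both $m$ and $l$ in $e^X\Omega$. For these $l$ we shall show that
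\begin{equation}\label{pointwise}
\Theta(\cX,\varphi_\tau)(l)=\sum_\eta\ \sum_{\delta\in(P\cap R^\eta)(F)\bs P(F)}\vartheta^\eta(\delta l)+O_j(e^{-jt}),
\end{equation}
where $\vartheta(l)=\sum_{v\in\cX_{u,c}}\int_{V^{u>c}(\A)}\varphi_\tau(l,v+v')\,dv'$. Integrating \eqref{pointwise} over $n\in[N]$ gives the proposition.

Suppose $\delta\in L(F)$ contributes to the left side. Then $w=\delta^{-1}w_0$ is rational and $e^{-X}w\in\Omega$. By the product formula, the components of $w$ of negative $u$-weight vanish. So $w'=\lim_{a\to\infty}e^{-au}w$ exists, and it lies in the closed orbit $Lw_0$. A limit of this kind that lies in the same geometric orbit as $w$ is $N(F)$-conjugate to $w$ \cite[Theorems 3.1 and 3.3]{BMRT}. Since $w'$ is fixed by $e^{\RR u}$, we conclude that $\delta\in R(F)\eta P(F)$ for some $\eta$. This $\eta$ is unique, because $w\mapsto w'$ is equivariant for $P\to M$.

We may now assume $\eta=1$ and $\delta\in P(F)$. There are $O(e^{Ct})$ contributing $\delta$. For each of them, the Iwasawa decomposition of $R$ gives $\delta l=ry$ with $r\in(P\cap R)(\A)$ and $y\in\Omega$. Projecting to $M$, we see that the Levi component of $e^{-tu}r$ lies in $M(F)e^{X-tu}\Omega$. By (R3), after multiplying $r$ on the left by an element of $(P\cap R)(F)$, we have $r=e^{tu}r'$ with $\|r'\|\ll e^{C\epsilon t}$. Then
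$$
\varphi_\tau(ry,v)=\xi(r)\,\phi(e^{tc}e^{-tu}v),\qquad\text{where }\phi(v)=\varphi(y,e^{\tau-tc}r'^{-1}v).
$$
Here $\xi(r)\ll e^{Ct}$. The size of the support of $\phi$ and its level are $O(e^{C\epsilon t})$, and its derivatives of order $i$ are $O(e^{C(i+1)\epsilon t})$.

On the eigenspace $V^{u=c'}$, the operator $e^{tc}e^{-tu}$ is the scalar $e^{t(c-c')}$. For small $\epsilon$, therefore, only $v\in V^{u\geq c}$ contribute, and they have $O(e^{Ct})$ possible components in $V^{u=c}$. Poisson summation replaces the sum over $V^{u>c}(F)$ by the integral, with an error $O_j(e^{-jt})$ for all $j$. This proves \eqref{pointwise}.
\end{proof}

Admissible maps take dominant values, so $\kappa_*\Theta$ vanishes near non-dominant directions. Proposition \ref{asymp} with $c=\tau=0$, together with (D1) and (D2), shows that $\kappa_*\Theta(\cN,\varphi)$ is polyhedral. We put
$$
J(\varphi,\kappa):=\int^*\kappa_*\Theta(\cN,\varphi).
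$$
For $y$ finite ad\`elic we have $J(y\varphi,\kappa)=J(\varphi,\kappa(\cdot\,y^{-1}))$. So if $J(\varphi,\kappa)$ is independent of $\kappa$, it is unchanged when $\varphi$ is translated by $y$.

\begin{lemma}\label{variation}
Let $\kappa_0,\kappa_1$ be admissible. Then $J(\varphi,\kappa_a)$ is a polynomial in $a\in[0,1]$. Its derivative at $a$ is a finite linear combination of terms
$$
J\Big(\big({\textstyle\int_{\KK'}}k\varphi\,dk\big)^\eta_{u,0},\ \kappa'\Big).
$$
Here $u$ is a dominant ray, $\eta$ is critical, and the term is formed for the descended datum with $\fb+\RR u$ in place of $\fb$. The coefficients, the compact open sets $\KK'\subset\KK\cap L(\A)$ and the admissible maps $\kappa'$ depend only on $u,a,\kappa_0,\kappa_1$. We may use any rational refinement of the fan.
\end{lemma}

\begin{proof}
Apply Lemma \ref{homotopy} and Proposition \ref{asymp}. As $u$ is central in $M$, the function $\la u,\kappa_1^k(m)-\kappa_0^k(m)\ra$ depends only on $k$. Partition $\KK\cap L(\A)$ into finitely many compact open sets on which $\kappa_0^k$ and $\kappa_1^k$ are constant.
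\end{proof}

\section{Weighted orbital integrals}\label{orb}

We first treat data with $V=0$. Test functions are then functions on $L(\A)$.

\begin{proposition}\label{closed}
Suppose $V=0$. If $\xi\neq1$, then $J(\varphi,\kappa_L)=0$. If $\xi=1$, then
$$
J(\varphi,\kappa_L)=\vol(e^\fs\bs[R])\int_{R(\A)\bs L(\A)}\varphi(l)\,v_{R,\fb}(l)\,dl.
$$
\end{proposition}

\begin{proof}
Suppose $\xi\neq1$. Since $R(F)$ is dense in $R(\RR)$, we have $\xi_p\neq1$ for some prime $p$. We show by induction on $\dim E$ that $J(\varphi,\kappa)=0$ for all admissible $\kappa$.

The descended characters $\xi\delta_{P\cap R}^{-1}$ are again nontrivial at $p$. This is clear if $P\cap R=R$, and otherwise it holds because $|\xi|$ is trivial on the derived group of $R$. By Lemma \ref{variation} and induction, $J(\varphi,\kappa)$ is independent of $\kappa$, and hence $L(\QQ_p)$-invariant. The representation of $L(\QQ_p)$ compactly induced from $\xi_p$ has no nonzero invariant functional, as both groups are unimodular. So $J=0$.

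Suppose now that $\xi=1$. After conjugating by $L(F)$, we may assume that $A_0$ contains a maximal split torus of $R$. Then $\fs'=\fs\cap E$ is a union of cones of the fan. For $l\in L(\A)$, let $\omega_l$ be the image of Lebesgue measure on $\fs'$ under $\kappa_0(X)=\kappa_L(e^Xl)$. Then
\begin{equation}\label{fubini}
\kappa_{L*}\Theta(\{0\},\varphi)=\int_{e^\fs R(F)\bs L(\A)}\varphi(l)\,\omega_l\,dl.
\end{equation}

Let $C\subset\fs'$ be a nonzero cone and $u\in C$. Choose $w$ in the Weyl group of $L$ with $wC$ dominant. Let $MN$ be the parabolic subgroup defined by $wC$, and write $wl\in N(\A)m\KK$. By (R1) and (R2), we have $\kappa_0(X)=\kappa_M(e^{wX}m)$ for $X$ in a conical neighborhood of $u$ with $|X|\gg1+\log\|l\|$. In this region
\begin{equation}\label{equiv}
\kappa_0(X+v)=\kappa_0(X)+wv\quad(v\in\mathrm{span}\,C),\qquad \la wu,\kappa_0(X)\ra=\la u,X\ra+d(u,l).
\end{equation}
Let $D$ be the product, over all rays $v$, of the operators $\omega\mapsto\omega(\cdot+v)-\omega$. Then $D\omega_l$ is supported in a ball of radius $O(1+\log\|l\|)$, and its total variation is bounded by a power of that radius. A small positive power of the height is integrable on $e^\fs\bs[R]$. By (E3), we may therefore move $\int^*$ inside the integral in \eqref{fubini}.

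It remains to show that $\int^*\omega_l=\vol\Pi$, where $\Pi=\Pi(l)$. Let $\mathrm{pr}$ be the nearest point map onto $\Pi$, and put $\kappa_1(X)=(X-\mathrm{pr}\,X)^+$. By (R1), the difference $\kappa_1-\kappa_0$ is bounded. The support function $-d(\cdot,l)$ is linear on each cone $C$. So the face $\Pi_C$ of $\Pi$ on which $u\in C$ is maximal depends only on $C$, and its direction space is orthogonal to $C$.

For large $X$ near $u$, the point $\mathrm{pr}\,X$ is the point of $\Pi_C$ nearest to $X$. Hence $\kappa_1$ also satisfies \eqref{equiv}. Thus Lemma \ref{homotopy} applies, and its boundary terms vanish because $\la wu,\kappa_1-\kappa_0\ra=0$. So we may replace $\kappa_0$ by $\kappa_1$.

Up to a null set, $\fs'$ is the disjoint union of the sets $\Pi_C+C$. The image of Lebesgue measure under $\kappa_1$ is therefore $(\vol\Pi)$ times the unit mass at $0$, plus multiples of Lebesgue measures on nonzero cones. By (E2) its regularized integral is $\vol\Pi$.
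\end{proof}

For the rest of this section, we fix a datum and a rational point $\nu\in E\cap\fa_L$ such that $e^{\RR\nu}\subset R(\RR)$ and $[\nu,v]=v$ for all $v\in V$. Then $\cN=V(F)$. Put
$$
V^\reg=\{x\in V:2\nu\in[x,\fg\times\fg]\}.
$$
For $x\in V$, the element $2\nu-h_x$ centralizes $x$, so it is orthogonal to $[x,\fg\times\fg]$. In particular it is orthogonal to $h_x$, and
\begin{equation}\label{kempf}
\la2\nu,2\nu-h_x\ra=|2\nu-h_x|^2.
\end{equation}
It follows that $x\in V^\reg$ if and only if $h_x=2\nu$. In that case $[\Lie R,x]=V$ by the representation theory of $\mathfrak{sl}_2$. So $V^\reg$ is either empty or an open orbit.

Suppose it is not empty. Let $U_j\subset U$ be the eigenspace of $2\nu$ with eigenvalue $j$, and put
$$
\Delta(x)=\prod_{j>0}\det(x^j:U_{-j}\to U_j)^j,\qquad \psi(l)=\prod_{j\in\ZZ}\det(l|U_j)^j.
$$
Then $\Delta(rx)=\psi(r)\Delta(x)$ for $r\in R$, and the character $\psi$ of $L$ has differential $\la2\nu,\cdot\ra$. The polynomial $\Delta$ does not vanish on $V^\reg$. Conversely, if $\Delta(x)\neq0$, then $\psi$ is trivial on $R_x$, and \eqref{kempf} gives $h_x=2\nu$. Thus $V^\reg=\{\Delta\neq0\}$ is affine, and its points have reductive stabilizers. For the same reason as in \S\ref{defs}, we call $x\in V^\reg(F)$ relevant if $\xi$ is trivial on $R_x^\circ(\A)$.

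\begin{proposition}\label{zeta}
Let $\omega=\kappa_{L*}\Theta(V(F),\varphi)$. Outside a discrete set, $z\mapsto\ev_{z\nu}\hat\omega$ agrees with a meromorphic function on $\CC$. For $\mathrm{Re}\,z\gg0$ this function equals
$$
\sum_x\frac{\vol(e^{\fs_x}\bs[R_x^\circ])}{[R_x(F):R_x^\circ(F)]}\int_{R_x^\circ(\A)\bs L(\A)}\varphi(l,x)\,v_{R_x^\circ,\fb}(l)\,e^{-z\la\nu,Y(l)\ra}\,dl.
$$
Here $x$ runs over the relevant $R(F)$-classes in $V^\reg(F)$, and $\fs_x$ is the space $\fs$ for $R_x^\circ$. The expression converges absolutely.
\end{proposition}

\begin{proof}
Choose $D$ with $D\omega$ rapidly decreasing. Write $D=D_0D_1$, where $D_0$ collects the factors along vectors orthogonal to $\nu$. Then $\hat D_0(z\nu+s)=\hat D_0(s)$, and $\hat D_1(z\nu)\neq0$ outside a discrete set. Hence (E3) gives the first assertion.

Put $\varphi^z=e^{-z\la\nu,Y\ra}\varphi$. This is a test function for a twist $\xi^z$ of $\xi$, and $\ev_{z\nu}\hat\omega=J(\varphi^z,\kappa_L)$. Refine the fan by the hyperplane $\nu^\perp$. Choose $\beta\geq0$ in $C_c^\infty(\RR)$ with $\sum_{n\in\ZZ}\beta(t-n)=1$, and put $\beta_n(l)=\beta(\la\nu,Y(l)\ra-n)$.

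\emph{Step 1: the regular part.} Write $\Theta^\reg(\varphi)=\Theta(V^\reg(F),\varphi)$. Suppose $(\delta l,x)=(ry,rx')$ contributes to it, with $(y,x')\in\Omega$. The product formula gives $|\psi(r)|\,|\Delta(x')|=1$. So $\la\nu,Y(l)\ra$ is bounded below on the support of $\Theta^\reg(\varphi)$.

If $u\perp\nu$ and $e^{\RR u}\subset R(\RR)$, then $\Delta$ is invariant under $e^{\RR u}$. Hence $V^\reg(F)$ is saturated at $(u,0)$, and its descent is the regular set of the descended datum. By Proposition \ref{asymp}, there is an operator $D_0$ along rays in $\nu^\perp$ such that $D_0\kappa_*\Theta^\reg(\varphi)$ is negligible at all $u$ with $\la\nu,u\ra\leq0$.

In the remaining directions this measure has exponential growth. Therefore $e^{|X|}$ is integrable against $D_0\kappa_*\Theta^\reg(\varphi^z)$ when $\mathrm{Re}\,z$ exceeds a bound depending only on the datum. Since $D_0$ commutes with functions of $\la\nu,X\ra$, property (E3) gives
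\begin{equation}\label{Jreg}
J^\reg(\varphi^z,\kappa):=\sum_n\int^*\kappa_*\big(\beta_n\Theta^\reg(\varphi^z)\big)=\ev\Big(\big(D_0\kappa_*\Theta^\reg(\varphi^z)\big)^\wedge\big/\hat D_0\Big),
\end{equation}
and the sum converges absolutely. The right side does not involve $\beta$. So $J^\reg$ transforms under right translation in the same way as $J$.

\emph{Step 2: the singular part vanishes.} We show by induction on $\dim E$ that $J^{\rm sing}:=J-J^\reg$ vanishes at $(\varphi^z,\kappa)$ for all $\varphi$ and $\kappa$, once $\mathrm{Re}\,z$ exceeds a bound depending only on the datum.

For $\mathrm{Re}\,z\gg0$, only rays $u\perp\nu$ can have an $\eta$ that is critical for $\xi^z$. The proof of Lemma \ref{variation} also applies to $\beta_n\Theta^\reg$. This measure is supported over a slab around $\nu^\perp$, so again only rays $u\perp\nu$ occur. For these rays, descent commutes with multiplication by functions of $\la\nu,Y\ra$. The resulting polynomials in $a$ have degree bounded independently of $n$, so we may differentiate the sum in \eqref{Jreg} term by term. Hence the derivative of $J^{\rm sing}(\varphi^z,\kappa_a)$ is a combination of values of $J^{\rm sing}$ for data with smaller $E$. These vanish by induction. So $J^{\rm sing}$ is independent of $\kappa$, and it is $L(\QQ_p)$-invariant for any fixed prime $p$.

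Fix the components of $\varphi$ away from $p$. If $\varphi_p$ vanishes at all non-regular vectors, then $\Theta=\Theta^\reg$, and $J^{\rm sing}=0$ by \eqref{Jreg}. So $J^{\rm sing}$ is an invariant distribution supported on the finitely many orbits $R_x(\QQ_p)\bs L(\QQ_p)$ with $x$ not regular. By \cite[\S\S1--2]{BZ}, it vanishes unless, for one of these $x$, the restriction of $\xi^z$ to $R_x(\QQ_p)$ is the modulus character. By \eqref{kempf}, the group $R_x$ has a cocharacter over $\QQ_p$ that is not orthogonal to $\nu$. So this happens for at most one value of $\mathrm{Re}\,z$ for each orbit. This completes the induction.

\emph{Step 3: unfolding.} On the support of $\beta_n$, the id\`ele $\Delta(x')$ of Step 1 has norm bounded below, and it lies in a compact subset of $\A$. So it lies in a compact subset of $\A^\times$, and $x'$ lies in a compact subset of $V^\reg(\A)$. By Lemma \ref{finite}, the function $\beta_n\Theta^\reg(\varphi^z)$ is a finite sum over classes $x$. The summand for $x$ is $[R_x(F):R_x^\circ(F)]^{-1}$ times the theta series of the test function $\beta_n\varphi^z(\cdot,x)$ for the datum $(L,R_x^\circ,0,\xi,\fb)$. Proposition \ref{closed} evaluates its regularized integral, and summing over $n$ gives the stated formula.

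For absolute convergence, apply the same argument to $|\xi|$, to $\mathrm{Re}\,z$, and to a test function majorizing $|\varphi|$. All terms are then nonnegative by \eqref{weight}, and their sum \eqref{Jreg} is finite.
\end{proof}

\section{Geometric expansion}

Let $K_f(h)=\sum_{g\in G(F)}f(h^{-1}g)$ be the automorphic kernel restricted to $H(\A)$. We regard $\mu K_f$ as a measure on $e^{\fb_0}\bs[H]$.

\begin{theorem}\label{geometric}
Part {\rm(1)} of Theorem \ref{main} holds. The measure $\kappa_{H*}(\mu K_f)$ is polyhedral, and
$$
\int^*\kappa_{H*}(\mu K_f)=\lim_{z\to0}\sum_{\ff\in\mathcal F}\frac{b(\ff)}{z^{\dim\ff}}Z_\ff(f,z).
$$
The identity also holds separately for the elements whose semisimple part lies in a given $H(F)$-class.
\end{theorem}

The proof requires two results on dilations.

\begin{proposition}\label{recurrence}
For each datum and each test function $\varphi$ there is $\tau_0>0$ such that $J(\varphi_{n\tau_0},\kappa_L)$ is an exponential polynomial in the integer $n\geq0$.
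\end{proposition}

\begin{proof}
Fix a prime $p$, and let $S$ be the operator that multiplies the variable $v$ by $p^{-1}$ at the place $p$. We claim that there is a nonzero polynomial $q$ with $J(q(S)\varphi,\kappa)=0$ for all $\varphi$ and $\kappa$. We use induction on $\dim E$.

The operator $S$ commutes with right translations. Up to a nonzero scalar, it commutes with each descent. So there is a polynomial $q_1\neq0$ such that all the terms in Lemma \ref{variation} vanish for $q_1(S)\varphi$. The functional $\varphi\mapsto J(q_1(S)\varphi,\kappa)$ is then independent of $\kappa$ and $L(\QQ_p)$-invariant. As a function of $\varphi_p$, it factors through the coinvariants of the space of restrictions to nilpotent vectors. This space of coinvariants is finite-dimensional, because there are finitely many nilpotent orbits. Multiplying $q_1$ by the characteristic polynomial of $S$ on it proves the claim.

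Since $S$ is invertible, $J(S^n\varphi,\kappa_L)$ is an exponential polynomial in $n\in\ZZ$. Choose $n_0>0$ such that $\varphi$ is invariant under multiplication of $v$ by $p^{n_0}$ at the finite places other than $p$. If $n_0$ divides $n$, the substitution $v\mapsto p^nv$ in $\cN$ gives $\Theta(\cN,S^n\varphi)=\Theta(\cN,\varphi_{n\log p})$. So we may take $\tau_0=n_0\log p$.
\end{proof}

Now consider a datum with $L=H$ and $\fb=\fb_0$, and a right $\KK$-invariant test function $\varphi$. For $\ff\in\mathcal F$, descend at $(u,1)$ with $u\in\ff$. Put
\begin{equation}\label{omegaf}
\omega_\ff=\sum_{\eta\text{ critical}}\kappa_{L_\ff*}\Theta\big(\cN^\eta_{u,1},\varphi^\eta_{u,1}\big).
\end{equation}
Each term is formed with $\fb_\ff$ in place of $\fb_0$, so $\omega_\ff$ is a measure on $\fb_\ff^\perp$. By (D1) it does not depend on $u$. When $\ff$ is a vertex, every $\eta$ is critical.

\begin{proposition}\label{brion}
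We have $J(\varphi,\kappa_H)=\sum_\nu\int^*\omega_\nu$, where $\nu$ runs over the vertices in $\mathcal F$.
\end{proposition}

\begin{proof}
Let $\omega(\tau)=\kappa_{H*}\Theta(\cN,\varphi_\tau)$. Proposition \ref{asymp} approximates this family at each $(u,c)\neq0$. If $c=0$, or if $u/c$ is not a vertex, the approximation is a finite sum of eigenmeasures for a nonzero subspace, by (D2). There are finitely many such subspaces and exponents, and they do not depend on $\tau$.

At a vertex $\nu$, the element $e^{\tau\nu}$ acts on $V^{\nu=1}$ by the scalar $e^\tau$. So the approximation at $(\nu,1)$ is
$$
\omega_\nu(\tau)=\sum_\eta e^{\lambda_{\nu,\eta}\tau}\,\omega_{\nu,\eta}(\,\cdot-\tau\nu),
$$
where the $\omega_{\nu,\eta}$ are the summands of \eqref{omegaf} and the $\lambda_{\nu,\eta}$ are constants.

Choose $D$ that kills all approximations of the first kind and makes all $\omega_{\nu,\eta}$ rapidly decreasing. Then $D\omega_\nu(\tau)$ is negligible away from the half-line through $(\nu,1)$. Hence $D\omega(\tau)-\sum_\nu D\omega_\nu(\tau)$ is negligible at every $(u,c)$. By compactness, its transform is $O_j(e^{-j\tau})$ for $|s|\leq1$ and all $j$. By (E3),
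$$
J(\varphi_\tau,\kappa_H)=\sum_{\nu,\eta}e^{\lambda_{\nu,\eta}\tau}\ev\big(e^{-\tau\la s,\nu\ra}\hat\omega_{\nu,\eta}\big)+O_j(e^{-j\tau}),
$$
and the sum on the right is an exponential polynomial in $\tau$.

By Proposition \ref{recurrence}, the error term at $\tau=n\tau_0$ is an exponential polynomial in $n\geq0$. It decays faster than every exponential, so it is identically zero. Now take $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Suppose $g=\exp(v)\gamma\in G(F)$ and $h^{-1}g\in\mathrm{supp}\,f$. The characteristic polynomial of $a_g$ is rational and ad\`elically bounded, so it lies in a finite set. Once it is fixed, $v$ and $\gamma$ are given by polynomials in $g$. So $h^{-1}v$ and $h^{-1}\gamma$ lie in fixed compact sets. By Lemmas \ref{jordan} and \ref{finite}, only finitely many classes of $\gamma$ occur.

Fix one of them, and consider the datum $(H,H_\gamma^\circ,V_\gamma,\mu,\fb_0)$. There is a test function $\varphi$ with
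$$
\varphi(h,v)=\mu(h)f\big(h^{-1}(\exp(v)\gamma)\big)\qquad\text{for all nilpotent }v\in V_\gamma(\A).
$$
To construct it, extend $f$ to $\End(U_1)(\A)$, replace $\exp$ by a Taylor polynomial, and multiply by a cutoff function of $(h^{-1}\gamma,h^{-1}v)$. Its support is compact modulo $H_\gamma^\circ(\A)$ by Lemma \ref{finite}.

By Lemma \ref{jordan}, the class of $\gamma$ contributes $\iota^{-1}\Theta(\cN,\varphi)$ to $\mu K_f$, where $\iota=[H_\gamma(F):H_\gamma^\circ(F)]$. Its image under $\kappa_H$ is polyhedral, and this image does not change when $\varphi$ is averaged over $\KK$. So we may apply Proposition \ref{brion}.

Let $\nu$ be a vertex. By Proposition \ref{asymp} and (D3), the measure $\omega_\nu$ is polyhedral for the fan of cones $C_{\nu,\ff}$, where $\ff$ runs over the faces having $\nu$ as a vertex. Moreover, $(\omega_\nu)^{C_{\nu,\ff}}$ is $\omega_\ff$ if $\ff$ is dominant, and is $0$ otherwise. By Lemma \ref{BVlemma}, the function
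$$
\phi_\nu=\sum_\ff(-1)^{\dim\ff}I(C_{\nu,\ff}^\vee)\,\hat\omega_\ff
$$
is holomorphic at $0$, and $\phi_\nu(0)=\int^*\omega_\nu$.

Apply $\ev_{z\nu}$ with $z\neq0$ small. The two factors in each term depend on orthogonal variables, and the projection of $\nu$ to $\fb_\ff^\perp$ is $\nu_\ff$. So (E1) and (E2) give
$$
\phi_\nu(z\nu)=\sum_\ff(-z)^{-\dim\ff}\,\ev_\nu I(C_{\nu,\ff}^\vee)\cdot\ev_{z\nu_\ff}\hat\omega_\ff.
$$
Summing over $\nu$ and using \eqref{b}, we obtain
$$
J(\varphi,\kappa_H)=\lim_{z\to0}\sum_{\ff\in\mathcal F}b(\ff)\,z^{-\dim\ff}\,\ev_{z\nu_\ff}\hat\omega_\ff.
$$

It remains to identify $\iota^{-1}\ev_{z\nu_\ff}\hat\omega_\ff$ with the part of $Z_\ff(f,z)$ belonging to the class of $\gamma$. The point $\nu_\ff$ is rational and lies in the affine span of $\ff$. So Proposition \ref{zeta} applies, with $\nu=\nu_\ff$, to each summand of \eqref{omegaf}. Non-critical $\eta$ give no relevant elements, because $e^{\fb_\ff}$ fixes every point of $G_\ff$.

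The pairs $(\eta,x)$ index the $L_\ff(F)$-orbits on the set of pairs consisting of a point of $H(F)/H_\gamma^\circ(F)$ fixed by $e^\ff$ and a regular vector over it. By Jordan decomposition, this set maps $\iota$-to-one onto the elements of $G_\ff$ with semisimple part in the class of $\gamma$. If $(\eta,x)$ maps to $g$, then the connected stabilizer of $x$ is $(L_\ff)_g^\circ$, and the descended test function at $(l,x)$ is $f_\ff(l,g)$. Sum the reciprocal indices of Proposition \ref{zeta} over the pairs above one class $g$, and divide by $\iota$. The result is $[(L_\ff)_g(F):(L_\ff)_g^\circ(F)]^{-1}$. This gives the terms $c_\ff(g)\TRO_{\ff,g}(f,z)$, together with their convergence and continuation.
\end{proof}

\section{Spectral expansion}\label{spec}

For a standard parabolic subgroup $Q\leq G$, let $K_{Q,\chi}$ be the $\chi$-component of the kernel of $f$ acting on $L^2(N_Q(\A)Q(F)\bs G(\A))$. Put $K_\chi=K_{G,\chi}$, so that $K_f=\sum_\chi K_\chi$. We use the following standard facts.
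\begin{itemize}
\item[(S1)] The sum $\sum_\chi|K_{Q,\chi}|$ has moderate growth. So does the corresponding sum for any derivative, with the same exponent \cite[Corollary 4.6]{A1}.
\item[(S2)] The constant term of $K_\chi(g_1,g_2)$ along $Q$ in the variable $g_1$ is $\sum_{\delta\in Q(F)\bs G(F)}K_{Q,\chi}(g_1,\delta g_2)$ \cite[\S2]{A2}.
\item[(S3)] $K_{Q,\chi}(g_1,g_2)=0$ unless $HC_Q(g_1)-HC_Q(g_2)$ lies in a compact set independent of $\chi$. Also $K_{Q,\chi}(ag_1,ag_2)=\delta_Q(a)K_{Q,\chi}(g_1,g_2)$ for $a\in A_{M_Q}$.
\end{itemize}
Fact (S3) is clear for the full kernel. It passes to the components because the projection to $\chi$ commutes with $A_{M_Q}$ and with multiplication by functions of $HC_Q$.

\begin{proposition}\label{spectral}
The measures $\kappa_{H*}(\mu K_\chi)$ are polyhedral. The numbers
\begin{equation}\label{Jchi}
J_\chi(f):=\int^*\kappa_{H*}(\mu K_\chi)
\end{equation}
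are absolutely summable, with sum $\int^*\kappa_{H*}(\mu K_f)$. If $\chi$ is given by a cuspidal representation of ${}^1G(\A)$, then $J_\chi(f)$ is the absolutely convergent integral of $\mu K_\chi$ over $e^{\fb_0}\bs[H]$.
\end{proposition}

\begin{proof}
Let $u=(u_1,u_2)\in\fb_0^\perp$ be nonzero and dominant. Let $C$ be its cone, and let $P=MN\leq H$ be its parabolic subgroup. By symmetry we may assume $|u_2|\leq|u_1|$. Choose $\eta_i\in G(F)$ that conjugates the $i$th projection of $A_0$ into a fixed maximal split torus of $G$ and makes $u_i'=\eta_iu_i\eta_i^{-1}$ dominant. Let $Q\leq G$ be the parabolic subgroup defined by $u_1'$.

As in the proof of Proposition \ref{asymp}, it is enough to study $K_\chi$ at points $(h_1,h_2)\in e^X\Omega$ with $|X-tu|\leq\epsilon t$. The roots in $N_Q$ are positive on $u_1'$. By (S1) and the approximation of a function by its constant term \cite[I.2.10]{MW}, we may replace $K_\chi(h_1,h_2)$ by
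$$
\sum_{\delta\in Q(F)\bs G(F)}K_{Q,\chi}(\eta_1h_1,\delta\eta_2h_2).
$$
The absolute values of the errors have sum $O_j(e^{-jt})$ for all $j$. To see this, apply the approximation to $\sum\epsilon_\chi K_\chi$, uniformly in $|\epsilon_\chi|\leq1$.

Suppose $\delta$ contributes and lies in the Bruhat cell of $w$. By (S3) and \eqref{bruhat},
$$
t|u_1|^2\leq t\la u_1',wu_2'\ra+O(\epsilon t+1).
$$
For small $\epsilon$ and large $t$, the Cauchy--Schwarz inequality forces $wu_2'=u_1'$. Both $u_i'$ are dominant, so $u_1'=u_2'$ and $\delta\in Q(F)$. Thus the approximation is $K_{Q,\chi}(\eta_1h_1,\eta_2h_2)$ if $u_1'=u_2'$, and it is $0$ otherwise.

In the first case $\eta_1^{-1}\eta_2\in G(F)$ is fixed by $e^{\RR u}$, and hence by the exponential of the span of $C$. The approximation is left $P(F)N(\A)$-invariant. By (S3) it is an eigenfunction for the span of $C$, with an eigenvalue independent of $\chi$. It follows from (R2) that $\kappa_{H*}(\mu K_\chi)$ is polyhedral. It also follows that, for a single operator $D$, the measure $\sum_\chi|D\kappa_{H*}(\mu K_\chi)|$ is rapidly decreasing. Now (E3) gives the summability and the value of the sum.

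If $u_1'=u_2'$, then $Q\neq G$, since otherwise $u$ would lie in $\fb_0$. So for cuspidal $\chi$ all the approximations vanish, and $K_\chi$ is rapidly decreasing on $e^{\fb_0}\bs[H]$.
\end{proof}

We can now prove Theorem \ref{main}, which we restate.

\begin{theorem}
For every $f\in C_c^\infty(G(\A))$, the functions $Z_\ff(f,z)$ converge absolutely for $\mathrm{Re}\,z\gg0$ and continue meromorphically, and
$$
\lim_{z\to0}\sum_{\ff\in\mathcal F}\frac{b(\ff)}{z^{\dim\ff}}Z_\ff(f,z)=\sum_\chi J_\chi(f).
$$
The term of a cuspidal representation $\pi$ is $\TRT^\mu(\pi(f^1))$. If $f$ is $F$-supercuspidal at one place, the right side equals $\sum_\pi\TRT^\mu(\pi(f^1))$.
\end{theorem}

\begin{proof}
The identity follows from Theorem \ref{geometric} and Proposition \ref{spectral}.

Put $A_{G,H}=H(\A)\cap(A_G\times A_G)$ and ${}^2H=H(\A)\cap({}^1G(\A)\times{}^1G(\A))$, so that $H(\A)=A_{G,H}\times{}^2H$. In \cite{H}, the function $f^1$ on ${}^1G(\A)$ is the integral of the translates of $f$ over $A_{G,H}/e^{\fb_0}$. The trace $\TRT^\mu(\pi(f^1))$ is the integral over $H(F)\bs{}^2H$ of $\mu$ times the $\pi$-isotypic kernel of $f^1$; our $\mu(h_1,h_2)$ is written $\mu(h_1,h_2^{-1})$ there. Integrating $\mu K_\chi$ first over $A_{G,H}/e^{\fb_0}$, we see that $J_\chi(f)=\TRT^\mu(\pi(f^1))$ for compatible measures.

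Finally, if $f$ is $F$-supercuspidal at one place, then it acts with cuspidal image \cite[Lemma 5.3]{H}. So $K_\chi=0$ for all other $\chi$.
\end{proof}

\end{document}
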